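\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\title{Biased random walk on level sets of the Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\P{\mathbb{P}}
\def\PP{\mathbf{P}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\cF{\mathcal{F}}
\def\cT{\mathcal{T}}
\def\cP{\mathcal{P}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cE{\mathcal{E}}
\def\cB{\mathcal{B}}
\def\dist{\mathrm{dist}}
\def\pf{\noindent{\bf Proof.} }
\def\done{\hfill$\Box$\medskip}

\newtheorem{definition}{Definition}
\newtheorem{hyp}{Hypothesis}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\maketitle

\begin{abstract}
We study the random walk with bias $\lambda>0$ on the infinite cluster of the set where the Gaussian free field on $\Z^d$ exceeds a level $h$. We treat every level below the critical one $h_*$, and every direction of the bias. In dimension three there is no ballistic phase: however small the bias, the displacement at time $n$ is
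$\exp\{(\kappa+o(1))\log n/\log\log n\}$, where $\kappa=\pi(h_*-h)^2/(12\lambda)$.
In dimension at least four there is a sharp transition. Below a critical bias the displacement is of order $n$, and above it the displacement is $n^{\gamma+o(1)}$ with $\gamma<1$. The critical bias and the exponent are given by the decay rate of long finite clusters, which we show to exist. The long-range correlations of the field rule out the usual decomposition of the walk into independent pieces. We use instead a sampling inequality, which says that a rare local configuration of the field is also rare along the range of the walk.
\end{abstract}

\section{Introduction}

An external field may slow down a particle in a disordered medium, by pushing it into dead ends which it can leave only by moving against the field. Barma and Dhar \cite{BD} predicted this effect for percolation clusters. It was established for Galton-Watson trees by Lyons, Pemantle and Peres \cite{LPP}. For supercritical Bernoulli percolation, Berger, Gantert and Peres \cite{BGP} and Sznitman \cite{Sz} proved that the speed is positive at small bias and zero at large bias. Fribergh and Hammond \cite{FH} showed that one critical bias separates the two regimes, and found the displacement exponent in the second.

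These works rely on the independence of the medium, and one may ask whether their conclusions survive strong correlations. The closest result that we know is due to Fribergh and Popov \cite{FP}: on the three-dimensional interlacement set, the biased walk is slower than any power of time, whatever the strength of the bias.

In this paper, we answer the question for level sets of the Gaussian free field, the model of strongly correlated percolation studied in \cite{BLM,RS}. We find the displacement of the walk to leading logarithmic order, in every dimension $d\ge3$ and throughout the supercritical phase. The transition of \cite{FH} persists when $d\ge4$. It disappears when $d=3$, and is replaced by a law with an explicit constant.

Much is known about this medium. Its phase transition is sharp \cite{DGRS}, and the unbiased walk on its infinite cluster is diffusive \cite{PRS,DGRS}. Goswami, Rodriguez and Severo \cite{GRS} determined the tail of the radius of a finite cluster. Their estimates, recalled in Proposition \ref{grs}, are our percolation input. We know of no earlier result on the biased walk.

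\bigskip

We now define the model. Let $|\cdot|$ be the Euclidean norm. We write $B(x,r)=\{y\in\Z^d:|y-x|_\infty\le r\}$ and $B(r)=B(0,r)$. For integer $r$, we set $\partial B(x,r)=\{y:|y-x|_\infty=r\}$.

\begin{definition}
Let $d\ge3$, and let $g(x,y)$ be the expected number of visits to $y$ by simple random walk on $\Z^d$ from $x$. Under $\P$, the field $\varphi=(\varphi_x)_{x\in\Z^d}$ is centred Gaussian with covariance $g$. A site $x$ is open if $\varphi_x\ge h$, and closed otherwise. Clusters are nearest-neighbour components of open sites. The critical level $h_*\in\R$ is the supremum of those $h$ for which the cluster of the origin is infinite with positive probability.
\end{definition}

\begin{definition}
Let $\lambda>0$, and let $\ell\in\R^d$ be a unit vector. We call $x\cdot\ell$ the height of $x$. An edge between open sites $x$ and $y$ has conductance
$$c(x,y)=e^{\lambda(x+y)\cdot\ell},$$
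and all other edges have conductance zero. Set $\pi(x)=\sum_yc(x,y)$. Given $\varphi$, the walk $(X_n)$ starts at $0$ and jumps from $x$ to $y$ with probability $c(x,y)/\pi(x)$. It stays put if $\pi(x)=0$. We write $\PP$ for the joint law of field and walk.
\end{definition}

The following assumption is in force throughout.

\begin{hyp}
We have $d\ge3$, $h<h_*$ and $\lambda>0$. Almost sure statements about the walk are made on the event that the cluster of the origin is infinite.
\end{hyp}

Our first result concerns dimension three.

\begin{theorem}\label{three}
Let $d=3$. Almost surely,
$$
\lim_{n\to\infty}\frac{\log\log n}{\log n}\,\log(X_n\cdot\ell)=\frac{\pi(h_*-h)^2}{12\,\lambda}.
$$
\end{theorem}

In particular, the speed is zero for every bias, although the unbiased walk is diffusive. The constant does not depend on $\ell$. It comes from the cost of a long finite cluster, which we now introduce in all dimensions.

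\begin{definition}
Let $\cF_N$ be the event that the cluster of the origin is finite and contains a site of height at least $N$. Set $a_N=N/\log N$ if $d=3$, and $a_N=N$ if $d\ge4$.
\end{definition}

\begin{theorem}\label{rate}
The limit $\zeta=-\lim_{N\to\infty}a_N^{-1}\log\P(\cF_N)$ exists and lies in $(0,\infty)$.
\end{theorem}

When $d=3$, this is known from \cite{GRS}, with $\zeta=\frac\pi6(h_*-h)^2$. When $d\ge4$, \cite{GRS} gives exponential upper and lower bounds, and the new assertion is that the rate exists. This rate locates the transition.

\begin{theorem}\label{four}
Let $d\ge4$, and set $\gamma=\zeta/(2\lambda)$. Almost surely,
\begin{enumerate}
\item if $\gamma>1$, then $\liminf_{n}X_n\cdot\ell/n>0$;
\item if $\gamma\le1$, then $\lim_n\log(X_n\cdot\ell)/\log n=\gamma$.
\end{enumerate}
\end{theorem}

\noindent{\bf Remark.} The critical bias is thus $\zeta/2$. We do not prove that $X_n/n$ converges when $\gamma>1$, nor do we decide whether the speed vanishes when $\gamma=1$.

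\medskip

Both laws have the same explanation. A dead end of depth $N$ has probability about $e^{-\zeta a_N}$, and holds the walk for a time of about $e^{2\lambda N}$. If the walk makes about $L$ fair trials on its way to height $L$, then the deepest dead end that it meets satisfies $\zeta a_N\approx\log L$. The next result gives the number of trials. Let $\cR_n=\{X_0,\dots,X_n\}$ and $H_n=\max_{k\le n}X_k\cdot\ell$.

\begin{theorem}\label{range}
Almost surely, $H_n\to\infty$, $X_n\cdot\ell/H_n\to1$ and $\limsup_n|\cR_n|/H_n<\infty$.
\end{theorem}

Since $X_n\cdot\ell\le|X_n|\le|\cR_n|$, it follows that Theorems \ref{three} and \ref{four} also hold for $|X_n|$.

\subsection{The structure of the paper}

Section \ref{sectools} collects Gaussian and percolation estimates. In Section \ref{secsample}, we prove the sampling inequality, which shows that the trials are nearly fair, and we deduce Theorem \ref{range}. Section \ref{secmain} states two matching estimates on the probability of a dead end, and derives Theorems \ref{three}, \ref{rate} and \ref{four}. The plan of comparing the depth of a dead end with its probability is that of \cite{FH}. The two estimates are proved by surgery on the field, in Appendices \ref{appa} and \ref{appb}.

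Constants $c,C\in(0,\infty)$ may depend on $d,h,\lambda,\ell$ and may change from line to line. Standard facts about electrical networks may be found in \cite{LP}. Note that $\pi(x)$ is comparable to $e^{2\lambda x\cdot\ell}$ whenever it is non-zero.

\section{Gaussian estimates and good sites}\label{sectools}

\subsection{Shifting and decoupling the field}

For a finitely supported function $f$, set
$$\|f\|^2=\frac1{2d}\sum_{\{x,y\}}\big(f(x)-f(y)\big)^2\le2\sum_xf(x)^2,$$
the first sum being over the edges of $\Z^d$. If $u$ is harmonic on the finite support of $\chi$, summation by parts gives
\begin{equation}\label{cutoff}
\|\chi u\|^2=\frac1{2d}\sum_{\{x,y\}}u(x)u(y)\big(\chi(x)-\chi(y)\big)^2 .
\end{equation}
By a bump on $B(y,r)$, we mean a $[0,1]$-valued function that equals one on $B(y,r)$, vanishes off $B(y,2r)$, and has squared norm at most $Cr^{d-2}$. The squared norm of a maximum of bumps is at most the sum of their squared norms.

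For finite $U\subset\Z^d$, the Markov property gives $\varphi=\psi^U+\eta^U$. Here $\eta^U$ is harmonic in $U$ and equals $\varphi$ off $U$. The field $\psi^U$ vanishes off $U$, is independent of $\varphi$ off $U$, and has density proportional to $e^{-\|\psi\|^2/2}$. For $y\in U$, the variance of $\eta^U(y)$ is an average of values $g(y,z)$ with $z\notin U$, so that
\begin{equation}\label{var}
\mathrm{Var}\,\eta^U(y)\le C\,\dist(y,U^c)^{2-d}.
\end{equation}

We write $\Psi(p)=\sqrt{\log(1/p)}$. The first lemma is a form of the Cameron-Martin formula.

\begin{lemma}\label{shift}
Let $\xi=\varphi$ and let $f$ be finitely supported; or let $\xi=\psi^U+\eta$ with $\eta$ deterministic, and let $f$ be supported in $U$. For any event $E$,
$$\big|\Psi(\P(\xi\in E))-\Psi(\P(\xi+f\in E))\big|\le\|f\|/\sqrt2 .$$
\end{lemma}

\pf Write the two probabilities as $e^{-a}$ and $e^{-b}$, and set $I=\|f\|^2/2$. The Cameron-Martin formula and H\"older's inequality give $a\ge b/p-I/(p-1)$ for all $p>1$. If $b>I>0$, the choice $p=\sqrt b/(\sqrt b-\sqrt I)$ yields $\sqrt a\ge\sqrt b-\sqrt I$. This inequality is trivial in the remaining cases, and $a$ and $b$ play symmetric roles. \done

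To open or close a site by a shift, we need a bound on the field there. The following comparison is familiar from the study of entropic repulsion \cite{BDZ}.

\begin{lemma}\label{bounded}
Let $\Lambda$ be finite with $|\Lambda|\ge C$, and let $E$ be determined by which sites of $\Lambda$ are open. Then
$\P\big(E,\ \max_\Lambda|\varphi|\le2\log|\Lambda|\big)\ge\P(E)/2$.
\end{lemma}

\pf We may suppose that $E$ specifies the state of every site of $\Lambda$. Set $m=\log|\Lambda|$. The inverse of $g|_{\Lambda\times\Lambda}$ is the identity minus a substochastic matrix. Hence the density $\rho$ of $\varphi|_\Lambda$ satisfies $\rho(u\vee v)\rho(u\wedge v)\ge\rho(u)\rho(v)$, and $\rho(u-m)/\rho(u)$ is increasing in $u$. If $u\in E$ and $v\ge h$ on $\Lambda$, then $u\wedge v\in E$ and $u\vee v\ge h$. By the Holley-Preston criterion \cite{Pr}, the law of $\varphi|_\Lambda$ given $E$ is stochastically dominated by that of $\varphi|_\Lambda+m$ given $\min_\Lambda\varphi+m\ge h$. Thus
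$$\P\big(\max\nolimits_\Lambda\varphi>2m\,\big|\,E\big)\le\frac{\P(\max_\Lambda\varphi>m)}{\P(\min_\Lambda\varphi\ge h-m)}\le\frac14$$
for large $|\Lambda|$. The minimum is treated symmetrically. \done

\begin{lemma}\label{decouple}
There is $c_0>0$ with the following property. Let $r\ge1$, and let $y_1,\dots,y_n$ satisfy
\begin{equation}\label{sparse}
\sum_{j\ne i}\big(r/|y_i-y_j|\big)^{d-2}\le c_0\qquad\text{for every }i.
\end{equation}
If $E_i$ is determined by the field in $B(y_i,r)$, then $\P(\bigcap_iE_i)\le\prod_i\P(E_i)^{1/2}$.
\end{lemma}

\pf Let $\mu_i$ be a function supported in $B(y_i,r)$, and set $s_i^2=\langle\mu_i,g\mu_i\rangle$. By Cauchy-Schwarz, $|\langle\mu_i,f\rangle|\le s_i\|f\|$. Applying (\ref{cutoff}) with a bump, we find that
$$|\langle\mu_i,u\rangle|\le Cs_i\,r^{(d-2)/2}\max_{B(y_i,2r+1)}|u|$$
if $u$ is harmonic in $B(y_i,2r)$. Use this first with $\mu_j$ and $u=g(x,\cdot)$, and then with $\mu_i$ and $u=g\mu_j$. The result is
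$$|\langle\mu_i,g\mu_j\rangle|\le Cs_is_j\big(r/|y_i-y_j|\big)^{d-2}.$$
For small $c_0$, the covariance matrix of the vectors $\varphi|_{B(y_i,r)}$ is therefore at most twice its block-diagonal part. Under this condition, \cite[Theorem 1]{CDP} states that the mean of a product of non-negative functions of the blocks is at most the product of their $L^2$ norms. \done

\subsection{The percolation input}

\begin{prop}[Goswami, Rodriguez and Severo \cite{GRS}]\label{grs}
Let $N\ge3$.
\begin{enumerate}
\item At any level other than $h_*$, the probability that the cluster of the origin is finite and meets $\partial B(N)$ is at most $Ce^{-ca_N}$. If $d\ge4$, it is at least $e^{-CN}$.
\item At any level below $h_*$, with probability at least $1-Ce^{-ca_N}$, exactly one component of the open sites in $B(2N)$ meets both $B(N)$ and $\partial B(2N)$.
\item If $d=3$, the probability that the cluster of the origin is finite and contains $x$ is
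$\exp\{-(\frac\pi6(h_*-h)^2+o(1))|x|/\log|x|\}$ as $|x|\to\infty$.
\end{enumerate}
\end{prop}

Until Theorem \ref{rate} is proved, we define $\zeta=\frac\pi6(h_*-h)^2$ if $d=3$, and $\zeta=\liminf_N-N^{-1}\log\P(\cF_N)$ if $d\ge4$. Proposition \ref{grs} and the symmetries of the lattice give
\begin{equation}\label{zeta}
0<\zeta<\infty,\qquad\P(\cF_N)\le e^{-(\zeta-o(1))a_N}.
\end{equation}

\begin{definition}
Let $M\ge3$ be an integer. A site $y$ is $M$-good if an open path joins $B(y,M-1)$ to $\partial B(y,2M+2)$, and exactly one component of the open sites in $B(y,2M)$ meets both $B(y,M)$ and $\partial B(y,2M)$. This component is the crossing cluster of $(y,M)$. Other sites are $M$-bad.
\end{definition}

Goodness is determined by the field in $B(y,3M)$, and
\begin{equation}\label{bad}
\P(y\text{ is }M\text{-bad})\le Ce^{-ca_M}.
\end{equation}
Indeed, part 2 of Proposition \ref{grs} gives the second requirement. At scale $\lfloor M/4\rfloor$, it also gives an open path of diameter at least $\lfloor M/4\rfloor$ in $B(y,M/2)$. By part 1, this path lies in an infinite cluster, except on an event of the stated probability.

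The open path in the definition crosses the neighbouring annuli as well. This gives the \emph{gluing property}: if $(y,M)$ is good, then its crossing cluster meets that of $(y,M+1)$, and that of $(y',M)$ for $|y'-y|_\infty\le1$, provided that these pairs are good.

A \emph{chain} is a sequence of sites whose consecutive terms are at $\ell^\infty$-distance at most one. Rounding the points at unit spacing along a segment or ray gives a chain within distance $\sqrt d/2$ of it.

\begin{definition}
A site $x$ is $(m,m')$-regular if, for each integer $M\in[m,m']$, all sites of $B(x,M^2)$ are $M$-good.
\end{definition}

\begin{lemma}\label{highway}
Let $x$ lie in an infinite cluster, and let $m\ge C$ be an integer.
\begin{enumerate}
\item If $x$ is $(m,\infty)$-regular, the effective resistance from $x$ to infinity is at most $e^{Cm}/\pi(x)$.
\item If $R\ge m^2$ and $x$ is $(m,2\sqrt R)$-regular, there is an open path in $B(x,4R)$ from $x$ to a height exceeding $x\cdot\ell+2R$, of resistance at most $e^{Cm}/\pi(x)$.
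\end{enumerate}
\end{lemma}

\pf For integers $t\ge0$, let $y_t$ be the rounding of $x+t\ell$, and set $M_t=\max\{m,\lceil\sqrt{t+2}\,\rceil\}$. The site $x$ lies in the crossing cluster of $(y_0,M_0)$. We glue along the pairs $(y_t,M_t)$, $(y_{t+1},M_t)$, $(y_{t+1},M_{t+1})$. This produces a connected open set, the resistances of whose edges sum to at most
$$\sum_{t\ge0}CM_t^d\exp\{-2\lambda(x\cdot\ell+t-CM_t)\}\le e^{Cm}/\pi(x).$$
This proves the first part. For the second, stop at $t=\lfloor3R\rfloor$. \done

Let $\Gamma(x)$ be the expected number of visits to $x$, given $\varphi$, by the walk started at $x$. It equals $\pi(x)$ times the resistance from $x$ to infinity. By (\ref{bad}) and Lemma \ref{highway}, it is almost surely finite on infinite clusters.

\section{Rare sites in the range of the walk}\label{secsample}

\subsection{A sampling inequality}

\begin{definition}
For a possibly random set $A\subset\Z^d$, let
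$$\cS(A)=\sup_{n\ge0}\frac{|A\cap\cR_n|}{|\cR_n|}.$$
For an event $E$ of the field, $\cS(E)$ denotes $\cS(\{x:\varphi_{x+\cdot}\in E\})$.
\end{definition}

Note that $\cS$ is countably subadditive. We will use the following fact. Suppose that $I_1,I_2,\dots$ are indicators, each of which has conditional mean at most $p$ given its predecessors. Then
\begin{equation}\label{maximal}
\PP\Big(\sup_j\,j^{-1}(I_1+\dots+I_j)>t\Big)\le p/t .
\end{equation}
To see this, dominate the sequence by independent Bernoulli variables and apply the maximal ergodic inequality.

\begin{prop}\label{sample}
Let $\epsilon\in(0,1/2]$, and let $E$ be determined by the field in $B(r)$, where $r\ge C$ is an integer. For all $t>0$,
$$\PP\big(\cS(E)>t\big)\le C_\epsilon\,r^C\big(\P(E)^{1-\epsilon}+e^{-r}\big)/t .$$
\end{prop}

When the walk enters a large cube, it has not seen the interior. The event $E$ remains rare at the centre of the cube unless the boundary values are unusual. Unusual boundary values are themselves a rare event at the centre of a still larger cube, and we iterate.

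\medskip

\pf Set $r_0=r$ and $r_k=r_{k-1}^{4d}$. For $k\ge1$, define
$$G_k=\Big\{\sum_{y\in B(r_{k-1}+1)}\eta^{B(r_k)}(y)^2\le1\Big\}.$$
By (\ref{var}), $\P(G_k^c)\le\exp\{-r_k^{1/2}\}$. Let $E_1=E$, and $E_k=G_{k-1}^c$ for $k\ge2$. Then $E_k$ is determined by the field in $B(r_{k-1}+1)$. By considering the first $k$ for which $G_k$ occurs, we see that
\begin{equation}\label{cascade}
E\subset\bigcup_{k\ge1}(E_k\cap G_k)\qquad\text{almost surely.}
\end{equation}

Let $q(\eta)=\P(\psi^{B(r_k)}+\eta\in E_k)$. Suppose that $\eta$ and $\eta'$ both satisfy the inequality defining $G_k$. Lemma \ref{shift}, applied to the restriction of $\eta'-\eta$ to $B(r_{k-1}+1)$, gives $\Psi(q(\eta'))\le\Psi(q(\eta))+2$. We integrate $q(\eta')$ over $G_k$, whose probability is at least $1/2$, and obtain $\Psi(\P(E_k))\le\Psi(q(\eta))+3$. Hence
\begin{equation}\label{condbd}
\P\big(E_k\cap G_k\,\big|\,\varphi\text{ off }B(r_k)\big)\le p_k:=C_\epsilon\P(E_k)^{1-\epsilon}.
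\end{equation}

Fix $k$, and fix one of the $n_k=(2r_k+3)^d$ cosets of $(2r_k+3)\Z^d$. The cubes $B(x,r_k+1)$ centred in this coset are disjoint. List them in the order in which the walk first visits them. Let $I_j$ indicate that $E_k\cap G_k$ occurs at the centre of the $j$-th cube, with $I_j=0$ if there is no such cube.

Until it visits $B(x,r_k+1)$, the walk uses only the field off $B(x,r_k)$. The indicators of the other cubes are also determined by this field. By (\ref{condbd}), the bound (\ref{maximal}) therefore applies with $p=p_k$.

At most $|\cR_n|$ of the cubes have been visited by time $n$. So the contribution of the coset to $\cS(E_k\cap G_k)$ is at most the supremum in (\ref{maximal}). We use (\ref{cascade}) and allow each coset the threshold $t/(2^kn_k)$, finding that
$$\PP(\cS(E)>t)\le t^{-1}\sum_{k\ge1}2^kn_k^2p_k .$$
The first term of the sum is at most $C_\epsilon r^C\P(E)^{1-\epsilon}$. The others total at most $C_\epsilon e^{-r}$. \done

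We will apply this result through the Borel-Cantelli lemma. Let $b\ge2$ be an integer, and let $E_N$ be determined by the field in $B(N^b)$. Then, almost surely, for all large $N$,
\begin{equation}\label{bc}
\cS(E_N)\le N^{C_b}\big(\P(E_N)^{1-\epsilon}+e^{-N^2}\big).
\end{equation}

\subsection{Leaving a slab}

As in \cite{FH}, we need to know where the walk leaves a slab, without regard to how long it takes to do so. We use a hole-filling argument, along surfaces that avoid the dead ends.

Let $\alpha\in(0,1/8]$ be a small constant, to be fixed below. For a large integer $D$, set $R=D^\alpha$ and
$$Q(x)=\{y\in B(x,D/4):|(y-x)\cdot\ell|\le R\}.$$
The walk leaves $Q(x)$ \emph{through the top} if its exit site has height exceeding $x\cdot\ell+R$.

\begin{lemma}\label{slab}
There are events $\cH_D$, determined by the field in $B(5D)$, such that $\P(\cH_D^c)$ decays faster than any power of $D$, and the following holds for large $D$. On $\cH_D$, for every $x\in B(2D)$ in an infinite cluster, the walk from $x$ leaves $Q(x)$ through the top with probability at least $1-e^{-\lambda R}$.
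\end{lemma}

\pf Set $m=\lceil\alpha\log D\rceil$ and $m_1=\lceil\log^3D\rceil$. Call a site \emph{weak} if it is not $(m,m_1)$-regular. Weakness is determined within distance $\log^7D$, and has probability $p\le\exp\{-c\log D/\log\log D\}$. Let $\cH_D$ be the event that
\begin{enumerate}
\item every site of $B(4D)$ is $M$-good for all $M\in[m_1,2\sqrt R]$, and
\item no path of weak sites in $B(4D)$ has $\ell^\infty$-diameter at least $R$.
\end{enumerate}
The first condition fails with superpolynomially small probability, by (\ref{bad}). Suppose that the second fails, and set $k=\lceil\log D\rceil$. There is then a site of $B(4D)$ with a weak site at $\ell^\infty$-distance $i\lceil\log^9D\rceil$ from it, for each $1\le i\le k$. By Lemma \ref{decouple}, this has probability at most $CD^d\big((\log D)^Cp^{1/2}\big)^k$, which is also superpolynomially small.

Now assume $\cH_D$. Part 2 of Lemma \ref{highway} applies with $m$ at each site of $B(3D)$ that lies in an infinite cluster and is not weak. It applies with $m_1$ even if the site is weak. We work in the cluster of $x$, and translate so that $x=0$.

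Let $u(y)$ be the probability that the first site outside $Q(0)$ visited by the walk from $y$ has height in $[-R,R]$. Then $u$ is harmonic for the walk in $Q(0)$, and vanishes at heights outside $[-R,R]$. For $1\le j\le J=\lfloor D/(80R)\rfloor$, let $\cE_j$ be the sum of $c(y,z)(u(y)-u(z))^2$ over the edges in $B(20jR)$.

For $j<J$, let $\Omega$ be the union of $B((20j+10)R)$ with the components of weak sites that meet or adjoin it. Its outer boundary $\partial\Omega$ has no weak site and lies in $B((20j+12)R)$. At each site of $\Omega$, the function $u$ is harmonic or zero. Summation by parts gives
$$\cE_j\le\sum_{y\in\Omega,\,z\notin\Omega}c(y,z)\,u(y)\big(u(z)-u(y)\big)\le\sum_{z\in\partial\Omega}\pi(z)u(z)^2 .$$
If $z\in\partial\Omega$ and $u(z)\ne0$, the path from $z$ given by Lemma \ref{highway} ends at a zero of $u$. By Cauchy-Schwarz, $\pi(z)u(z)^2$ is at most $e^{Cm}$ times the energy of $u$ on this path. The path lies in $B(20(j+1)R)\setminus B(20jR)$, and any edge is used by at most $(9R)^d$ of the paths. Therefore
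$$\cE_j\le(9R)^de^{Cm}(\cE_{j+1}-\cE_j).$$
The constant $C$ here does not depend on $\alpha$. We fix $\alpha$ so small that the prefactor is at most $D^{1/4}$. Since $J\ge D^{3/4}$ and $\cE_J\le CD^de^{2\lambda R}$, iteration gives $\cE_1\le\exp\{-D^{1/3}\}$. The path from the origin then shows that $u(0)^2\le e^{Cm_1}\cE_1$, so that $u(0)\le e^{-2\lambda R}$.

It remains to consider exit sites $y$ of height below $-R$. By Lemma \ref{highway}, the mean number of visits to $0$ before the exit is at most $e^{Cm_1}$. By reversibility, an excursion from $0$ hits $y$ with probability at most $\pi(y)/\pi(0)$. Such an exit thus has probability at most $CD^de^{Cm_1}e^{-2\lambda R}$. The lemma follows. \done

\subsection{The proof of Theorem \ref{range}}

\begin{definition}
Let $D$ be a power of two, and let $x$ be visited by the walk. Let $\sigma_1$ and $\sigma_2$ be the first times, after the first visit to $x$, at which the walk is outside $B(x,D)$ and $B(x,2D)$. The site $x$ fails at scale $D$ if either
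\begin{enumerate}
\item the walk has height at most $x\cdot\ell+1$ at some time in $[\sigma_1,\sigma_2]$, or
\item it visits $x$ more than $D\,\Gamma(x)$ times before $\sigma_1$.
\end{enumerate}
Let $D(x)$ be the least power of two such that $x$ fails at no scale $D\ge D(x)$.
\end{definition}

Once the walk has visited $x$ and then left $B(x,D(x))$, it stays above height $x\cdot\ell+1$ for ever. In particular, the total number $V_x$ of visits to $x$ satisfies
\begin{equation}\label{visits}
V_x\le D(x)\Gamma(x).
\end{equation}

\begin{lemma}\label{moments}
Almost surely, $\sup_n|\cR_n|^{-1}\sum_{x\in\cR_n}D(x)^k<\infty$ for every $k$.
\end{lemma}

\pf Fix the field, and suppose that $\cH_D$ occurs at $x$. Divide the walk from $x$ into stages: a stage that begins at $z$ ends on leaving $Q(z)$. Except with probability $CDe^{-\lambda R}$, all stages that begin before $\sigma_2$ end through the top, since $CD$ such stages take the walk out of $B(x,2D)$. In this case, the first two stages end before $\sigma_1$, and the later ones stay at height at least $x\cdot\ell+R$. So failure of the first kind has probability at most $CDe^{-\lambda R}$. Failure of the second kind has probability at most $e^{1-D}$, since the number of visits to $x$ is geometric with mean $\Gamma(x)$.

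As $x$ ranges over a coset of $(4D+3)\Z^d$, the time intervals from the first visit to $x$ until $\sigma_2$ are disjoint. We apply (\ref{maximal}) to each coset, and then the Borel-Cantelli lemma. This shows that the sites which fail at scale $D$, and at which $\cH_D$ occurs, form a set whose value of $\cS$ decays faster than any power of $D$. By (\ref{bc}), the same is true of $\cS(\cH_D^c)$. Summing over scales, we find that $\cS(\{x:D(x)>D\})$ decays faster than any power of $D$, which implies the lemma. \done

\noindent{\bf Proof of Theorem \ref{range}.} By Lemma \ref{moments}, there is a finite random $D_0$ such that, for all $n$, at least half of the sites of $\cR_n$ have $D(x)\le D_0$. Among such sites with height in $[k,k+1)$, let $x$ be the first to be visited. All the others lie in $B(x,D_0)$. The walk never goes below height $-\sqrt d\,D(0)$. Hence
$$|\cR_n|\le2(2D_0+1)^d\big(H_n+\sqrt d\,D(0)+2\big).$$
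Since $|\cR_n|\to\infty$, this gives the first and third assertions.

Lemma \ref{moments} with $k=2$ now shows that $\max_{x\in\cR_n}D(x)=O(H_n^{1/2})$. Considering a site of $\cR_n$ of height $H_n$, we obtain $X_n\cdot\ell\ge H_n-O(H_n^{1/2})$. \done

\section{The proof of Theorems \ref{three}, \ref{rate} and \ref{four}}\label{secmain}

We use two notions of dead end. The first is wide enough to account for every long delay. The second is a structure that can be planted in front of the walk.

\begin{definition}
Let $\Lambda_N=\{y\in B(N^4):y\cdot\ell\ge-N\}$, and let $\cK$ be the cluster of the origin within $\Lambda_N$. The trap event $\cT_N$ is that $\cK$ contains a site of height less than $-N+1$, and no site of height at least $N^2$.
\end{definition}

\begin{prop}\label{upper}
We have $\P(\cT_N)\le e^{-(\zeta-o(1))a_N}$.
\end{prop}

\begin{definition}
Fix a neighbour $\mathbf e$ of the origin of maximal height, so that $\mathbf e\cdot\ell\ge d^{-1/2}$. Let $U_N=\{y\in B(N^2):y\cdot\ell\ge0\}$. The pocket event $\cP_N$ is that
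\begin{enumerate}
\item the origin is open, and
\item the cluster of $\mathbf e$ in $\Z^d\setminus\{0\}$ contains a site of height at least $N$, and lies in $U_N$ together with its neighbours.
\end{enumerate}
A function $\eta$ is calm if $|\eta(y)|\le(1+y\cdot\ell)^{-1/2}\log N$ for all $y\in U_N\cap B(N^2/2)$.
\end{definition}

The event $\cP_N$ is determined by the field in $U_N$. By (\ref{var}),
\begin{equation}\label{calm}
\P(\eta^{U_N}\text{ is not calm})\le Ce^{-c\log^2N}.
\end{equation}

\begin{prop}\label{lower}
Uniformly in calm $\eta$, we have $\P(\psi^{U_N}+\eta\in\cP_N)\ge e^{-(\zeta+o(1))a_N}$.
\end{prop}

These two propositions are proved in the appendices.

\medskip

\noindent{\bf Proof of Theorem \ref{rate}.} By Proposition \ref{lower} and (\ref{calm}), $\P(\cP_N)\ge e^{-(\zeta+o(1))a_N}$. By Lemma \ref{bounded}, we may also require that $\varphi_0\le C\log N$. Lowering $\varphi_0$ by $O(\log N)$ then closes the origin. This leaves a finite cluster at $\mathbf e$ that rises at least $N-1$ above $\mathbf e$. Lemma \ref{shift} gives $\P(\cF_{N-1})\ge e^{-(\zeta+o(1))a_N}$, which matches (\ref{zeta}). \done

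\begin{lemma}\label{green}
For each $\epsilon>0$, almost surely, for all large $N$,
$$\cS\big(\{x:\Gamma(x)>e^{(2\lambda+\epsilon)N}\}\big)\le e^{-(\zeta-\epsilon)a_N}.$$
\end{lemma}

\pf Set $m=\lfloor N^{3/2}\rfloor$. Suppose that the origin lies in an infinite cluster, that $\cT_N$ does not occur, and that all sites of $B(N^4)$ are $(m,\infty)$-regular.

We claim that $\cK$ contains a site $z$ of height at least $N^2$. If $\cK$ has a site of height less than $-N+1$, this holds because $\cT_N$ does not occur. Otherwise $\cK$ is the whole cluster of the origin in $B(N^4)$, and we apply part 2 of Lemma \ref{highway} with $R=N^3$.

The resistance from $0$ to $z$ is at most $CN^{4d}e^{2\lambda N}$. That from $z$ to infinity is at most $e^{Cm-2\lambda N^2}$. Thus $\Gamma(0)\le e^{(2\lambda+\epsilon)N}$ for large $N$.

The quantity to be bounded is therefore at most $\cS(\cT_N)+\sum_{M\ge m}\cS(E_M)$, where $E_M$ is the event that $B(2M^3)$ contains an $M$-bad site. By (\ref{bc}) and (\ref{bad}), the sum is eventually at most $\exp\{-N^{5/4}\}$. The first term is controlled by (\ref{bc}) and Proposition \ref{upper}. \done

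\begin{lemma}\label{slow}
For each $\epsilon>0$, almost surely, for all large $N$, the walk takes at least $ce^{2\lambda N}$ steps to reach height $L=e^{(\zeta+2\epsilon)a_N}$.
\end{lemma}

\pf Set $r=2dN^2$ and $J=\lfloor L/r\rfloor-1$. For $1\le j\le J$, let $x_j$ be the first site of height at least $jr$ that the walk visits, and put $o_j=x_j+\mathbf e$. The sites visited before $x_j$ are lower than $x_j$, so that their neighbours are lower than $o_j$. The walk up to $x_j$ thus uses no value of the field in $o_j+U_N$.

Call $j$ calm if the harmonic part of the field in $o_j+U_N$ is calm after translation. Call $j$ a success if $\cP_N$ occurs at $o_j$, and the walk steps from $x_j$ to $o_j$, then to $o_j+\mathbf e$, and then avoids $o_j$ for $ce^{2\lambda N}$ steps.

Suppose that $\cP_N$ occurs at $o=o_j$, and let $b$ be a highest site of the pocket. The step to $o$ has probability at least $c$. There is an open path from $o$ to $b$ in $o+U_N$. Hence the walk from $o$ hits $b$ before returning to $o$ with probability at least $cN^{-2d}$. An excursion from $b$ hits $o$ with probability at most $\pi(o)/\pi(b)\le Ce^{-2\lambda N}$.

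Condition on the walk up to $x_j$ and on the field off $o_j+U_N$. By the above and Proposition \ref{lower}, a calm $j$ is a success with conditional probability at least $p=e^{-(\zeta+\epsilon)a_N}$. The conditioning determines whether $j$ is calm, and the status of every earlier index.

Let $Z_j=(1-p)^{-1}\mathbf 1\{j\text{ is not a success}\}$ if $x_j$ exists and $j$ is calm, and let $Z_j=1$ otherwise. By successive conditioning, $Z_1\cdots Z_J$ has mean at most one. So the probability that there are at least $J/2$ calm indices and no success is at most $(1-p)^{J/2}$. This is summable in $N$.

By Theorem \ref{range}, the walk visits $O(L)$ sites before reaching height $L$. By (\ref{bc}) and (\ref{calm}), the number of indices that are not calm is $O(LN^{-3})$, which is eventually less than $J/2$. There is thus a success for every large $N$, and it takes place below height $L$. \done

\noindent{\bf Proof of Theorems \ref{three} and \ref{four}.} By Theorem \ref{range}, the quantities $X_n\cdot\ell$, $H_n$ and $|\cR_n|$ are eventually within random constant factors of one another. Lemma \ref{slow}, with $N=\lceil(2\lambda)^{-1}\log n+C\rceil$, gives
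$$\log H_n\le(\zeta+o(1))\,a_{(\log n)/(2\lambda)}.$$
This is the required upper bound in both theorems. For the lower bounds, we use $n\le\sum_{x\in\cR_n}V_x$.

Let $d\ge4$ and $0<p<\gamma$. By Lemma \ref{green}, the average of $\Gamma^p$ over $\cR_n$ is bounded in $n$. This holds for every such $p$. By (\ref{visits}), Lemma \ref{moments} and H\"older's inequality, the average of $V^p$ is bounded as well. If $\gamma>1$, we take $p=1$ and find that $n=O(|\cR_n|)$. If $\gamma\le1$, then $p<1$, and
$$n^p\le\sum_{x\in\cR_n}V_x^p=O(|\cR_n|).$$
Letting $p$ increase to $\gamma$ completes the proof of Theorem \ref{four}.

Let $d=3$, and fix a small $\epsilon>0$. Let $N\ge3$ be minimal such that $(\zeta-\epsilon)a_N>\log|\cR_n|$. By Lemma \ref{green}, for large $n$, no site of $\cR_n$ has $\Gamma(x)>e^{(2\lambda+\epsilon)N}$. By (\ref{visits}) and Lemma \ref{moments},
$$n\le|\cR_n|^2e^{(2\lambda+\epsilon)N}\le e^{(2\lambda+2\epsilon)N}.$$
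Hence
$$\log|\cR_n|\ge(\zeta-\epsilon)a_{N-1}\ge\Big(\frac{\zeta-\epsilon}{2\lambda+2\epsilon}-o(1)\Big)\frac{\log n}{\log\log n}.$$
Since $\zeta/(2\lambda)=\pi(h_*-h)^2/(12\lambda)$, this proves Theorem \ref{three}. \done

\appendix

\section{The proof of Proposition \ref{upper}}\label{appa}

We turn a trap into a finite cluster by closing its entrance. The difficulty is that the entrance may be wide. We show that, near the bottom of $\Lambda_N$, there is a height at which it can be closed at negligible cost.

Fix $\epsilon\in(0,1/4)$ and a large constant $C_0$. Set $M=\lceil\log^4N\rceil$ and $K=\lceil\log N\rceil$, and
$$
(w,M')=\begin{cases}
\big(N/\log^{10}N,\ C_0MK\log\log N\big)&\text{if }d=3,\\
\big(N^{1/(2d)},\ C_0M\big)&\text{if }d\ge4.
\end{cases}
$$
In this appendix, good and bad refer to scale $M$.

\subsection{Finding a clean layer}

For $1\le j\le J=\lfloor\epsilon N/M'\rfloor$, let $t_j=-N+jM'$. The $j$-th layer is the set of $y\in B(N^4)$ with $|y\cdot\ell-t_j|\le d$. It is \emph{clean} if it does not contain $K$ bad sites at mutual distance at least $w$.

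Suppose that no layer is clean, and choose $K$ such sites in each. Fix one of the chosen sites. In any layer, at most one chosen site is at distance less than $w/2$ from it. With $r=3M$, the sum in (\ref{sparse}) is therefore at most
$$C\sum_{i=1}^J\Big(\frac M{iM'}\Big)^{d-2}+CK\sum_{i=0}^J\Big(\frac M{w+iM'}\Big)^{d-2}.$$
When $d=3$, this is at most $C(M/M')(\log N+K\log\log N)+o(1)$. When $d\ge4$, it is at most $C(M/M')^2+o(1)$. In both cases, it is less than $c_0$ if $C_0$ is large. By Lemma \ref{decouple} and (\ref{bad}),
\begin{equation}\label{noclean}
\P(\text{no layer is clean})\le\big(CN^{4d}e^{-ca_M}\big)^{JK}\le e^{-cJKa_M}.
\end{equation}
The quantity $JKa_M$ has order $N/(\log\log N)^2$ when $d=3$, and order $N\log N$ when $d\ge4$. In both cases, it is much larger than $a_N$.

Let $F$ be the event that $B(N^4)$ contains $k=\lfloor N/20\rfloor$ bad sites at mutual distance at least $N^2$. The same lemma gives, for large $N$,
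\begin{equation}\label{eventF}
\P(F)\le e^{-N\log N}.
\end{equation}

\subsection{Locating the entrance}

Suppose that $\cT_N$ occurs, that $F$ does not, and that the layer at height $t=t_j$ is clean.

Consider a chain of good sites $y$, starting in $\cK$, whose cubes $B(y,2M)$ lie in $\Lambda_N$. The diameter of $\cK$ is at least $N-1$, so the first site belongs to its own crossing cluster. By the gluing property, $\cK$ contains all the crossing clusters along the chain.

We claim that
\begin{equation}\label{notrail}
\begin{array}{l}
\cK\cap B(3N^3)\text{ does not contain $k$ sites of height at least}\\
-N+M'/2\text{ at mutual distance at least }10N^2.
\end{array}
\end{equation}
Indeed, from any such site, follow the chain in direction $\ell$ for a distance $2N^2$. It must contain a bad site, because $\cK$ does not reach height $N^2$. With $k$ starting sites, the event $F$ would occur.

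Let $\cK'\subset\cK$ be the cluster of the origin in $\{y\in B(N^4):y\cdot\ell\ge t\}$. By (\ref{notrail}), $\cK'\subset B(N^3)$. Let $Z$ be the set of sites in $\cK'$ of height less than $t+1$. An open path from the origin cannot leave $\cK'$ without visiting $Z$.

Let $Y$ be a maximal set of bad sites in the clean layer at mutual distance at least $w$. Then $|Y|<K$, and every bad site of the layer is within distance $w$ of $Y$. We claim that, for a large constant $C_1$,
\begin{equation}\label{entrance}
Z\subset\bigcup_{y\in Y}B(y,C_1Kw).
\end{equation}
Suppose that $z\in Z$ lies outside this union. Since $d\ge3$, there is a two-dimensional plane through $z$ orthogonal to $\ell$. Seen from $z$ in this plane, the Euclidean ball of radius $2w$ about a point of $Y$ subtends an angle of at most $C/(C_1K)$. So some ray from $z$ in the plane misses all of these balls.

The chain along the first $N^3$ units of this ray lies in the clean layer, and consists of good sites. Its crossing clusters lie in $\cK$, at height at least $t-CM\ge-N+M'/2$. This contradicts (\ref{notrail}), and proves (\ref{entrance}).

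\subsection{Closing the entrance}

The pair $(t,Y)$ takes at most $N^{CK}=e^{o(a_N)}$ values. Fix one, and let $E$ be the event that $\cT_N$ occurs, that $\cK'\subset B(N^3)$, and that (\ref{entrance}) holds. By Lemma \ref{bounded}, we lose at most half of the probability of $E$ by requiring that $|\varphi|\le m$ on $B(N^4)$, where $m=2\log|B(N^4)|$.

Let $\chi$ be the maximum of bumps on the cubes in (\ref{entrance}), and set $f=-(m+|h|+1)\chi$. Then
$$\|f\|^2\le CK(Kw)^{d-2}\log^2N=o(a_N).$$
Adding $f$ opens no site and closes every site of $Z$. The cluster of the origin thus becomes finite. The support of $f$ lies below height $-(1-2\epsilon)N-1$, so this cluster still has a site of height at most $-(1-2\epsilon)N$. By Lemma \ref{shift} and the symmetry $y\mapsto-y$,
$$\Psi\big(\P(\cF_{(1-2\epsilon)N})\big)\le\Psi\big(\P(E)/2\big)+o(\sqrt{a_N}).$$
By (\ref{zeta}), $\P(E)\le\exp\{-((1-2\epsilon)\zeta-o(1))a_N\}$, uniformly in $(t,Y)$. We sum over $(t,Y)$, add (\ref{noclean}) and (\ref{eventF}), and let $\epsilon$ tend to zero. \done

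\section{The proof of Proposition \ref{lower}}\label{appb}

Write $U=U_N$. Suppose that $K\subset U\cap B(N^2/2)$ has at most $\nu$ sites in each unit interval of heights. For calm $\eta$, we then have
\begin{equation}\label{calmcost}
\|\eta\mathbf 1_K\|^2\le C\nu\log^3N .
\end{equation}

\subsection{Dimension three}

We lower the field along a tube, so that a core is just supercritical and a shell around it is just subcritical. This is the mechanism behind the lower bound in \cite{GRS}. We then attach the core to the origin by a corridor.

Fix $\delta\in(0,1/8)$. Set $\Delta=h_*-h$, $w=N^\delta$, $s=\lceil N^{1-\delta/2}\rceil$ and $M=\lfloor\sqrt w/8\rfloor$. Let $\varrho(y)$ be the distance from $y$ to the segment joining $s\mathbf e$ and $s\mathbf e+N\ell$. Define $f(y)=-\Phi(\varrho(y))$, where
$$\Phi=\Delta-\delta\ \text{ on }[0,\sqrt w\,],\qquad\Phi=\Delta+\delta\ \text{ on }[w,4w],\qquad\Phi=0\ \text{ on }[N^{1-\delta},\infty),$$
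and $\Phi(\varrho)$ interpolates linearly in $\log\varrho$ on the two remaining intervals. The function $f$ is supported in $U$.

Since $f$ is constant where $\varrho\le\sqrt w$, the sum $\|f\|^2$ is asymptotic to $\frac16\int|\nabla f|^2$. The two end caps contribute $O(N^{1-\delta})$. In cylindrical coordinates, we obtain
\begin{equation}\label{energy}
\frac{\|f\|^2}2=\Big(\frac\pi6+o(1)\Big)\Big(\frac{(\Delta+\delta)^2}{1-2\delta}+8\delta\Big)\frac N{\log N}.
\end{equation}

Let $O=\{j\mathbf e:0\le j\le s\}\cup B(s\mathbf e,M)$. Let $O'$ consist of the sites $y\notin O$ that have $\varrho(y)>\sqrt w$ and adjoin some $j\mathbf e$ with $1\le j\le s$. Both sets lie in $U$, by the choice of $\mathbf e$. Set $K=\{\varrho\le4w+1\}\cup O\cup O'$.

Let $A$ be the event, determined by a field $\xi$ on $K$, that
\begin{enumerate}
\item a path in $\{\xi\ge h_*-\delta\}\cap\{\varrho\le\sqrt w\}$ joins $B(s\mathbf e,M)$ to a site of height at least $N$;
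\item no path in $\{\xi\ge h_*+\delta\}\cap\{w\le\varrho\le4w\}$ joins $\{\varrho\le w+1\}$ to $\{\varrho\ge4w-1\}$;
\item $|\xi|\le\log N$ on $O\cup O'$.
\end{enumerate}
Then $\P(\varphi\in A)\to1$. For the first condition, use (\ref{bad}) at level $h_*-\delta$, and glue along the segment. For the second, use part 1 of Proposition \ref{grs} at level $h_*+\delta$. By (\ref{calm}), there is therefore a calm $\eta'$ such that $\P(\psi^U+\eta'\in A)\ge1/2$.

Set $f'=2\log N\,(\mathbf 1_O-\mathbf 1_{O'})$, so that $\|f'\|^2=o(a_N)$. We claim that, if $\xi\in A$, any field equal to $\xi+f+f'$ on $K$ belongs to $\cP_N$. In such a field, $O$ is open, $O'$ is closed, and the path in the first condition is open. Once the origin is removed, an open path from $\mathbf e$ can leave the corridor only into the core $\{\varrho\le\sqrt w\}$. By the second condition, it cannot cross the shell except along the corridor. This proves the claim.

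Given a calm $\eta$, let $\tilde f=f+f'+(\eta'-\eta)\mathbf 1_K$. We have shown that $\P(\psi^U+\eta+\tilde f\in\cP_N)\ge1/2$. By (\ref{calmcost}) with $\nu=Cw^2$, we have $\|\tilde f\|=\|f\|+o(\sqrt{a_N})$. We apply Lemma \ref{shift} and (\ref{energy}), and let $\delta$ tend to zero. \done

\subsection{Dimension at least four}

Here $\zeta$ has been defined as a lower limit. We take a scale $n$ at which it is nearly attained, and string together finite clusters of this size, which we call beads. The main step is to show that a bead is thin enough for its probability to be insensitive to boundary conditions.

Fix $\epsilon\in(0,1)$, and take $n$ large with $\P(\cF_n)\ge e^{-(\zeta+\epsilon)n}$. Compare sites by the lexicographic order on $(y\cdot\ell,y\cdot\mathbf e)$. For a site $z$, let $\cB$ be the event that the cluster $\cK_0$ of the origin lies in $B(C_2n)$, that $0$ is a minimal site of it, and that $z$ is a maximal one. Use part 1 of Proposition \ref{grs} with $C_2$ large, and take a union bound over the two extreme sites. This gives a site $z$ such that
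$$z\cdot\ell\ge n,\qquad\P(\cB)\ge e^{-(\zeta+2\epsilon)n}.$$

Set $s=n^{9/10}$, and let $a>0$ satisfy $a^2=ns^{2-d}\log^2n$. Define
$$V=\{y\in B(2C_2n):-s<y\cdot\ell<z\cdot\ell+s\},\qquad V'=\{y:\dist(y,V^c)\ge s/2\}.$$
Let $\bar V$ be $V$ together with its outer boundary, and set $m=2\log|\bar V|$. Call $\theta$ \emph{admissible} if it is harmonic in $V$, with $|\theta|\le m$ on $\bar V$ and $|\theta|\le a$ on $V'$.

\begin{lemma}\label{bead}
If $n$ is large enough then, for every admissible $\theta$,
$$\P\big(\psi^V+\theta\in\cB,\ \max\nolimits_V|\psi^V+\theta|\le3m\big)\ge e^{-(\zeta+5\epsilon)n}.$$
\end{lemma}

\pf Set $M=\lceil\log^4n\rceil$, $w=\lceil n^{1/3}\rceil$ and $n'=\lceil n/\log^2n\rceil$. For $n'$ sites at mutual $\ell^\infty$-distance at least $w$, the sum in (\ref{sparse}) with $r=3M$ is at most $C(M/w)^{d-2}n^{2/d}$. This tends to zero because $d\ge4$. By Lemma \ref{decouple}, the probability that $B(2C_2n)$ contains $n'$ such sites, all $M$-bad, is at most $e^{-cn\log^2n}$. We discard this event.

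On $\cB$, consider the $M$-bad sites within $\ell^\infty$-distance $M+1$ of $\cK_0$. Let $Y$ be a maximal subset of them at mutual $\ell^\infty$-distance at least $w$. Then $|Y|<n'$. Let $W$ be the complement of the infinite component of $\Z^d\setminus\bigcup_{y\in Y}B(y,w+1)$.

We claim that $W$ contains $\cK_0$ and its neighbours. Otherwise, some path from $\cK_0$ to infinity avoids the cubes $B(y,w)$. Each of its sites within distance $M+1$ of $\cK_0$ is good. The first site has its crossing cluster in $\cK_0$. By induction and the gluing property, so does every later site. This is impossible, since $\cK_0$ is finite.

There are $e^{o(n)}$ possible sets $Y$. For a given one, let $\cB_Y$ be the event that $\cB$ occurs and that $W$ contains $\cK_0$ and its neighbours. This event is determined by the states of the sites in $W$. We fix $Y$ such that $\P(\cB_Y)\ge e^{-(\zeta+3\epsilon)n}$.

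By (\ref{var}), the event $\max_{V'}|\eta^V|>a$ has probability at most $e^{-cn\log^2n}$. By this, Lemma \ref{bounded} and the maximum principle, there is an admissible $\theta'$ such that
\begin{equation}\label{onetheta}
\P\big(\psi^V+\theta'\in\cB_Y,\ \max\nolimits_V|\psi^V+\theta'|\le m\big)\ge e^{-(\zeta+4\epsilon)n}.
\end{equation}

Let $\chi$ be the maximum of $\mathbf 1_W$ and of bumps on the cubes $B(y,w+2)$, $y\in Y$. Each edge leaving $W$ lies in one of these cubes, so that $\|\chi\|^2\le Cn'w^{d-2}$. The set $W$ lies in the convex hull of the cubes. Hence the support of $\chi$ and its neighbours lie in $V'$. For admissible $\theta$, (\ref{cutoff}) gives
$$\|\chi(\theta'-\theta)\|^2\le Ca^2n'w^{d-2}\le Cn^2(w/s)^{d-2}\le Cn^{13/15}.$$
On the event in (\ref{onetheta}), the field $\psi^V+\theta+\chi(\theta'-\theta)$ belongs to $\cB$, and is bounded by $3m$ on $V$. Lemma \ref{shift} completes the proof. \done

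We now keep $n$ fixed and let $N$ tend to infinity. Set $k=\lceil N/n\rceil$ and $s'=\lceil3\sqrt d\,s\rceil$. For $0\le i<k$, let
$$p_i=s'\mathbf e+i(z+s'\mathbf e),\qquad V_i=p_i+V.$$
The cells $V_i$ lie in $U\cap B(N^2/2)$, and their ranges of heights are at least $s$ apart. The \emph{corridors} are the straight lattice paths from $0$ to $p_0$, and from $p_{i-1}+z$ to $p_i$ for $1\le i<k$. Let $O$ consist of the origin and the interior sites of the corridors. Let $O'$ be the set of sites off the corridors that adjoin an interior site. Then $O\cup O'\subset U$ and $|O\cup O'|\le Cks$.

By the Markov property, $\psi^U=\sum_i\psi^{V_i}+\theta$, where the terms are independent, and $\theta$ is a centred Gaussian field that is harmonic in each cell. The variance of $\theta(y)$ is at most $g(0,0)$ everywhere, and at most $Cs^{2-d}$ on each set $p_i+V'$.

Consider the event that $\theta$ is admissible in each cell, after translation, and that $|\theta|\le m$ on $O\cup O'$. It is an intersection of at most $Ckn^d$ events of the form $\{|\theta(y)|\le b\}$, each of probability at least $1-e^{-c\log^2n}$. \v Sid\'ak's inequality \cite{Si} states that, for a centred Gaussian vector, the probability of such an intersection is at least the product of the probabilities. For large $n$, this product exceeds $2^{-k}$.

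Given $\theta$, we apply Lemma \ref{bead} independently in each cell. For large $N$, it follows that, with probability at least
$$2^{-k}e^{-(\zeta+5\epsilon)nk}\ge e^{-(\zeta+6\epsilon)N},$$
the event $\cB$ occurs for $\psi^U$ at each $p_i$, and $|\psi^U|\le3m$ on $O\cup O'$.

Add the function $f=(3m+|h|+1)(\mathbf 1_O-\mathbf 1_{O'})$, which opens $O$ and closes $O'$. By the choice of $\mathbf e$, each site of $O'$ lies strictly between the endpoints of its corridor in the lexicographic order. So no site of a bead is closed. The cluster of $\mathbf e$ in $\Z^d\setminus\{0\}$ is now the union of the beads and $O\setminus\{0\}$, and it reaches height $kn\ge N$. Thus $\cP_N$ occurs, whatever the field may be outside $K=O\cup O'\cup\bigcup_iV_i$.

For calm $\eta$, let $\tilde f=f-\eta\mathbf 1_K$. We have shown that
$$\P(\psi^U+\eta+\tilde f\in\cP_N)\ge e^{-(\zeta+6\epsilon)N}.$$
By (\ref{calmcost}), $\|\tilde f\|^2\le Cks\log^2n+Cn^d\log^3N$. This is at most $\epsilon N$ if $n$, and then $N$, are large. Lemma \ref{shift} gives
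$$\Psi\big(\P(\psi^U+\eta\in\cP_N)\big)\le\big(\sqrt{\zeta+6\epsilon}+\sqrt\epsilon\,\big)\sqrt N .$$
Since $\epsilon$ is arbitrary, Proposition \ref{lower} follows. \done

\end{document}
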